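\documentclass[11pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\cH}{\mathcal H}
\newcommand{\bH}{\bar{\mathcal H}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\dcc}{d_{\mathrm{CC}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title{Coupling of the signature process of fBm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask when two copies of the signature of a fractional Brownian motion with parameter $H>1/4$ can be coupled without looking into the future. Our main result is that two Brownian signatures of order at least three, in dimension at least three and started from different points, never meet under any co-adapted coupling. This disproves a conjecture of Kendall. The obstruction persists when adapted drifts of finite energy are allowed. For every $H\neq1/2$, such a drift suffices to couple signatures of any order.
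\end{abstract}

\tableofcontents

\section{Introduction}

\noindent{\bf Background and motivation.} Let $B$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H\in(1/4,1)$. Its signature of order $N$,
\[
X_t=S_N(B)_t=\sum_{k=0}^N\int_{0<t_1<\dots<t_k<t}dB_{t_1}\otimes\cdots\otimes dB_{t_k},
\]
solves $dX_t=X_t\otimes dB_t$ on the free Carnot group $\G_N(\R^d)$. This is the local model for hypoelliptic equations without drift. Baudoin, Feng and Ouyang \cite{BFO} proved that $X_t$ has a smooth positive density with a Gaussian upper bound. For general hypoelliptic equations, the law of the signature is a basic tool in the density and hitting estimates of \cite{GOT,GW}.

Regularity of the density implies that the process forgets its starting point: the laws of $gX_t$ and $g'X_t$ merge as $t\to\infty$. One would like to realize this on paths, by a \emph{successful coupling}. This is a pair $B,B'$ of fBms such that $gS_N(B)_t=g'S_N(B')_t$ for all large $t$. The couplings that stochastic calculus constructs are \emph{co-adapted}, which means that neither noise uses the future of the other.

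For Brownian motion, the search for such couplings goes back to Ben Arous, Cranston and Kendall \cite{BCK}. They coupled a planar Brownian motion with its L\'evy area, which is the case $d=N=2$. Kendall and Price \cite{KP} treated iterated time integrals, and Kendall \cite{K07} solved the case $N=2$ in every dimension. In the same paper he conjectured that a successful co-adapted coupling exists for every finite family of iterated path and time integrals, provided the initial values are algebraically compatible. In particular, the Brownian signature should admit one for all $d$, $N$ and all $g,g'\in\G_N(\R^d)$. Banerjee and Kendall \cite{BK} continued this programme with polynomial integrals of a planar Brownian motion. Co-adapted couplings on the Heisenberg group are known to be less efficient than general ones \cite{BGM,BJ}. To our knowledge, no obstruction to their success had been found.

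\bigskip
\noindent{\bf Main results.} Fix $g\neq g'$ in $\G_N(\R^d)$ and write $X'=S_N(B')$. Let $\dcc$ be the Carnot-Carath\'eodory distance, and let $\tau$ be the time from which $gX_t$ and $g'X'_t$ agree forever. We prove the following.
\begin{itemize}
\item[(i)] For all $H>1/4$, $d$ and $N$, there is a successful coupling with
\[
\PP(\tau>t)\le C\,\dcc(g,g')\,t^{-H}.
\]
\item[(ii)] Let $H=1/2$, $d\ge3$ and $N\geq3$. Under every co-adapted coupling,
\[
\inf_{t\ge0}\dcc(gX_t,g'X'_t)>0\qquad\text{almost surely}.
\]
Thus Kendall's conjecture is false. The two processes still never meet if adapted drifts of finite energy are added to $B$ and $B'$.
\item[(iii)] For $d\ge3$, a successful co-adapted coupling exists if and only if $H=1/2$ and $N\le2$. In all other cases every co-adapted coupling has $\tau=\infty$ almost surely.
\item[(iv)] If $H\ne1/2$, then for all $d$ and $N$ there is an adapted Cameron-Martin shift $h$ such that $gS_N(B)_t=g'S_N(B+h)_t$ for all large $t$, almost surely. So for $d,N\ge3$, coupling by change of measure is possible exactly when $H\neq1/2$.
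\end{itemize}

We add some comments.

\begin{remark}
The central result is (ii). Statement (i) is a short consequence of \cite{BFO}, in the spirit of the smoothing estimates of \cite{BOZ}. It shows that adaptedness is the only source of the failure. The positive half of (iii) is Kendall's theorem.
\end{remark}

\begin{remark}
The idea behind (ii) is the following. Take $d=3$ and suppose that the two Brownian motions move in parallel. A discrepancy in the areas then drives part of the third level of the signature as a martingale whose covariance has eigenvalues in the ratio $4:3:3$. Their sum exceeds twice the largest. This is a familiar condition for transience, which also applies when the covariance is chosen adaptively \cite{PPS}. The difficulty is to show that no reflection or rotation, at any scale, can defeat this effect. We do so with an explicit homogeneous norm, of the kind introduced in \cite{HS}, whose logarithm is subharmonic for all co-adapted couplings at once.
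\end{remark}

\begin{remark}
The full signature determines a Brownian path \cite{LQ}. Theorem \ref{thm:main} shows that among Brownian motions of a common filtration, three levels are enough when $d\ge3$: if $S_3(B)_t=S_3(B')_t$ at some time $t$, then $B=B'$ on $[0,t]$.
\end{remark}

\begin{remark}
The phenomenon also occurs on compact manifolds. Let $\Gamma$ be a cocompact lattice in $\G_3(\R^3)$. The image of the Brownian signature in $\Gamma\backslash\G_3(\R^3)$ has a continuous positive transition density, so it converges to equilibrium exponentially fast. Two copies meet only if $\gamma gX_t=g'X'_t$ for some $\gamma$ in the countable set $\Gamma$. By (ii), co-adapted copies started from different points never do.
\end{remark}

\begin{remark}
Coupling by change of measure is the method of \cite{ATW}, and shifts of the noise are used to couple equations driven by fBm in \cite{Ha}. In (iv) the shift exploits the correlation between consecutive increments, which vanishes only for $H=1/2$. Our results do not cover $H=1/2$, $d=2$, $N\geq3$, where the transience described above is absent.
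\end{remark}

Section 2 fixes notation and Section 3 proves (i). Section 4 constructs the subharmonic norm. We deduce (ii) and (iii) in Section 5, and prove (iv) in Section 6.

\section{Preliminaries}

\subsection{Fractional Brownian motion}
We write $B_{s,t}=B_t-B_s$. Let $\cH$ be the completion of the $\R^d$-valued step functions on $[0,\infty)$ for the norm
\begin{equation}\label{eq:Hnorm}
\|\varphi\|_{\cH}^2=\E\Big|\int\varphi\cdot dB\Big|^2=c_H\int_\R|\hat\varphi(\xi)|^2|\xi|^{1-2H}d\xi .
\end{equation}
We use the Malliavin derivative $\mathbf D$, the divergence $\delta$ and the space $\mathbb D^\infty$ as in \cite{Nu}. The Cameron-Martin space is denoted by $\bH$. If $h_0=0$ and $\dot h\in C_c^\infty(0,\infty)$, then by duality
\[
\|h\|_{\bH}^2\le C[h]^2,\qquad [h]^2:=\int_\R|\widehat{\dot h}(\xi)|^2|\xi|^{2H-1}d\xi<\infty .
\]
The quantity $[h]$ is invariant under time shifts and under $h\mapsto L^Hh(\cdot/L)$.

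There is a Brownian motion $W$, with the same filtration as $B$, such that $B_t=\int_0^tK_H(t,s)dW_s$. Set $\nu=H-\frac12$, $Y_t=\int_0^ts^{-\nu}dB_s$ and $M_t=\int_0^ts^{-\nu}dW_s$. By \cite{NVV}, $M_t$ is a nonzero constant multiple of $\int_0^t(t-s)^{-\nu}dY_s$. Integrating in time gives
\begin{equation}\label{eq:NVV}
\int_0^tM_s\,ds=c\int_0^t(t-s)^{-\nu}Y_s\,ds,\qquad c\ne0 .
\end{equation}

\subsection{Signature and free Carnot groups}
Let $\mathfrak g$ be the free nilpotent Lie algebra of step $N$ over $\R^d$, and let $\G_N(\R^d)=\exp\mathfrak g$. The dilation $\Delta_\lambda$ multiplies the $k$-th layer by $\lambda^k$. The distance $\dcc$ is left invariant and homogeneous, and $\dcc(\mathbf 1,\cdot)$ is comparable to any homogeneous norm.

The signature is defined through the canonical rough path lift \cite[Chapter 15]{FV}. For $H=1/2$ it consists of Stratonovich integrals. The increment $X_s^{-1}X_t$ is a function of the increments of $B$ on $[s,t]$, and $(X_{\lambda t})_{t\ge0}$ has the law of $(\Delta_{\lambda^H}X_t)_{t\ge0}$. For continuous $h$ of bounded variation, $S_N(B+h)$ is defined by rough path translation.

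\begin{theorem}[{\cite[Theorem 3.3 and Lemma 4.2]{BFO}}]\label{thm:BFO}
The coordinates of $U=\log X_1$ belong to $\mathbb D^\infty$, and the inverse of the Malliavin matrix of $U$ has moments of all orders.
\end{theorem}

\subsection{Couplings}
\begin{definition}
A coupling is a pair $B,B'$ of fBms with parameter $H$ on one probability space. Its coupling time is
\[
\tau=\inf\{t:\ gX_s=g'X'_s\text{ for all }s\ge t\},
\]
and it is successful if $\tau<\infty$ almost surely. It is co-adapted if the associated Brownian motions $W,W'$ are both Brownian motions with respect to one filtration $(\cF_t)$.
\end{definition}

Co-adapted couplings are also called immersion couplings, and they include the Markovian ones. By the Kunita-Watanabe inequality, they satisfy $d\langle W'^j,W^i\rangle_t=(J_t)_{ji}\,dt$ for a predictable matrix $J_t$ of operator norm at most one.

\section{Existence of successful couplings}

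Let $\mu_t^g$ denote the law of $(gX_s)_{s\ge t}$.

\begin{lemma}\label{lem:TV}
We have $\|\mu^g_t-\mu^{g'}_t\|_{\mathrm{TV}}\le C\dcc(g,g')t^{-H}$.
\end{lemma}
\begin{proof}
By scaling we may take $t=1$. The path $(gX_s)_{s\ge1}$ is a function of $gX_1$ and $Z=(B_{1,s})_{s\ge1}$, so it suffices to compare the laws of $(gX_1,Z)$ and $(g'X_1,Z)$.

Let $\cH_1,\cH_2\subset\cH$ be the closed spans of the step functions supported in $[0,1]$ and in $[1,\infty)$. Let $P$ be the orthogonal projection onto $\cH_2^\perp$. The weight in \eqref{eq:Hnorm} is an $A_2$ weight, so the Hilbert transform is bounded for it \cite{HMW}. Hence multiplication by $\mathbf 1_{[0,1]}$ is bounded on $\cH$, and $\|\varphi\|\le C\|P\varphi\|$ for $\varphi\in\cH_1$. Since $\mathbf DU^i\in\cH_1$, Theorem \ref{thm:BFO} shows that the matrix $\Sigma_{ij}=\langle P\mathbf DU^i,P\mathbf DU^j\rangle$ has an inverse with entries in $\mathbb D^\infty$.

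For $v\in\R^d$, let $R_v$ be the right invariant vector field generated by $v$. Its coefficients $R^i_v$ in exponential coordinates are polynomials. Put
\[
\Xi_v=\sum_{i,j}R_v^i(U)(\Sigma^{-1})_{ij}P\mathbf DU^j .
\]
Let $f$ be a smooth compactly supported function of a group element and finitely many coordinates of $Z$. Since $\Xi_v\perp\cH_2$, we have $\langle\mathbf Df(X_1,Z),\Xi_v\rangle=R_vf(X_1,Z)$. Therefore
\[
|\E R_vf(X_1,Z)|\le\|f\|_\infty\,\E|\delta(\Xi_v)|\le C|v|\,\|f\|_\infty .
\]
Applying this to left translates of $f$ gives $|\frac d{ds}\E f(\gamma_sX_1,Z)|\le C|\dot\gamma_s|\|f\|_\infty$ along any horizontal curve $\gamma$. Integrate from $g$ to $g'$.
\end{proof}

\begin{theorem}\label{thm:exist}
There is a coupling with $\PP(\tau>t)\le C\dcc(g,g')t^{-H}$ for all $t>0$.
\end{theorem}
\begin{proof}
Goldstein's theorem \cite{Go} couples two random sequences in a Polish space so that, for every $k$, the probability that they differ somewhere from index $k$ on is the total variation distance between their laws from index $k$ on. Apply it to the successive pieces of $gX$ and $g'X$ over intervals of length $\dcc(g,g')^{1/H}$, and use Lemma \ref{lem:TV}.
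\end{proof}

If the first layers of $g$ and $g'$ differ, the rate $t^{-H}$ is optimal, as it already is for $B_t$.

\section{A subharmonic norm}

In this section we construct a homogeneous norm on a group of step three whose logarithm is subharmonic for every co-adapted coupling.

\subsection{A quotient of the free Carnot group}
Let $\mathbb S$ be the space of traceless symmetric $3\times3$ matrices, with $\langle T,T'\rangle=\tr(TT')$. For $u,v\in\R^3$ set
\[
u\odot v=\tfrac12(uv^{\mathsf T}+vu^{\mathsf T})-\tfrac13(u\cdot v)I\in\mathbb S .
\]
Then $\langle T,u\odot v\rangle=u\cdot Tv$ and
\begin{equation}\label{eq:odot}
\langle u\odot v,u'\odot v'\rangle=\tfrac12(u\cdot u')(v\cdot v')+\tfrac12(u\cdot v')(v\cdot u')-\tfrac13(u\cdot v)(u'\cdot v').
\end{equation}
For a unit vector $n$, writing $T$ in an orthonormal basis containing $n$ gives
\begin{equation}\label{eq:T}
\tfrac34(n\cdot Tn)^2+|n\times Tn|^2\le\tfrac12|T|^2 .
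\end{equation}

Let $\mathfrak k=\R^3\oplus\R^3\oplus\mathbb S$, with elements $\zeta=(x,a,T)$. For $u,v$ in the first layer and $a$ in the second, define
\[
[u,v]=(0,\tfrac32u\times v,0),\qquad[a,v]=(0,0,4\,a\odot v).
\]
Brackets of total degree larger than three vanish. The Jacobi identity holds because the cyclic sum of $(u\times v)w^{\mathsf T}$ is $\det(u,v,w)I$. So $\mathfrak k$ is a stratified Lie algebra of step three, and we let $\mathbb K=\exp\mathfrak k$.

For $v,v'\in\R^3$, put $D=v'-v$ and $M=\frac12(v+v')$. By the Baker-Campbell-Hausdorff formula, the derivative of $\log(e^{-\eps v}e^\zeta e^{\eps v'})$ at $\eps=0$ is $D+[\zeta,M]+\frac1{12}[\zeta,[\zeta,D]]$. This is the vector field
\begin{equation}\label{eq:sigma}
\sigma_{v,v'}(\zeta)=\Big(D,\ \tfrac32\,x\times M,\ 4\,a\odot M-\tfrac12(x\times D)\odot x\Big).
\end{equation}
Let $\sigma_1,\dots,\sigma_6$ correspond to the canonical basis of $\R^3\times\R^3$. For a $3\times3$ matrix $J$ of norm at most one, define
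\[
\cL_J=\frac12\sum_{i,j=1}^6A_{ij}\sigma_i\sigma_j,\qquad A=\begin{pmatrix}I&J^{\mathsf T}\\J&I\end{pmatrix}.
\]
If $J$ is orthogonal, then $\cL_J=\frac12\sum_i\sigma_{v_i,Jv_i}^2$ for every orthonormal basis $(v_i)$ of $\R^3$.

For $\zeta\ne0$, define $\rho(\zeta)>0$ by
\begin{equation}\label{eq:rho}
\frac{|x|^2}{\rho^2}+\frac{|a|^2}{\rho^4}+\frac{|T|^2}{2\rho^6}=1,
\end{equation}
and set $\rho(0)=0$. This is a homogeneous norm, smooth away from $0$, and $\rho\ge|x|$.

\subsection{Reduction to four numbers}
Until Theorem \ref{thm:sub} we work at a point where $\rho=1$. Set
\[
p=|x|^2,\quad q=|a|^2,\quad r=\tfrac12|T|^2,\quad m=p+4q+9r,
\]
so that $p+q+r=1$ and $1\le m\le9$. Define the vectors
\begin{gather*}
\alpha=x+\tfrac34\,x\times Tx,\qquad\beta=3\,a\times x+6\,Ta,\\
w=(3+p)a-3(a\cdot x)x-\tfrac4m\,\alpha\times\beta .
\end{gather*}
For $v\in\R^3$ let $Z(v)=(x\times v)\cdot Tv$. This quadratic form has trace zero. For a unit vector $n$, put $y=|x\times n|^2\in[0,p]$ and
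\begin{gather*}
E_0=\tfrac92p+\tfrac{40}3q-\tfrac2m|\beta|^2,\qquad E_3=12+\tfrac12p^2-\tfrac8m|\alpha|^2,\\
G=4+\tfrac14py-\tfrac94y-4q-\tfrac43(a\cdot n)^2-4Z(n)-\tfrac8m(\alpha\cdot n)^2+\tfrac2m(\beta\cdot n)^2,\\
E_1=E_0+G,\qquad E_2=E_3-G .
\end{gather*}
The number $E_j$ will correspond to reflecting $j$ directions of the noise.

\begin{lemma}\label{lem:reduce}
Let $J$ be orthogonal. There are a unit vector $n$ and an angle $\phi$ such that
\[
2(p+2q+3r)\,\cL_J\log\rho\ \ge\ E\cos^2\phi+E'\sin^2\phi-2(w\cdot n)\sin\phi\cos\phi,
\]
where $(E,E')=(E_0,E_2)$ if $\det J=1$, and $(E,E')=(E_1,E_3)$ if $\det J=-1$.
\end{lemma}
\begin{proof}
Let $\sigma=\sigma_{v,v'}$ and $V=\log\rho$, and regard $p,q,r$ as functions on $\mathfrak k$. Put $\ell=\frac12\sigma(p+2q+3r)$. Apply $\sigma$ twice to the identity $pe^{-2V}+qe^{-4V}+re^{-6V}=1$. At our point this gives
\begin{align*}
(p+2q+3r)\,\sigma^2V&=\tfrac12\sigma^2(p+q+r)-4\ell\,\sigma V+2m(\sigma V)^2\\
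&\ge\tfrac12\sigma^2(p+q+r)-\tfrac2m\ell^2 .
\end{align*}
By \eqref{eq:sigma}, $\ell=\alpha\cdot D+\beta\cdot M$. The derivative of $\sigma$ along itself is
\[
\big(0,\ \tfrac32D\times M,\ 6(x\times M)\odot M-\tfrac12(x\times D)\odot D\big).
\]
Using \eqref{eq:odot}, the lower bound above equals $Q(D)+Q'(M)+R(D,M)$, where
\begin{align*}
Q(D)&=|D|^2+\tfrac p{16}|x\times D|^2-\tfrac14Z(D)-\tfrac2m(\alpha\cdot D)^2,\\
Q'(M)&=\tfrac94|x\times M|^2+4q|M|^2+\tfrac43(a\cdot M)^2+3Z(M)-\tfrac2m(\beta\cdot M)^2,\\
R(D,M)&=\big(\tfrac32a-(a\cdot x)x\big)\cdot(D\times M)-\big((a\times x)\cdot D\big)(x\cdot M)\\
&\qquad-\tfrac4m(\alpha\cdot D)(\beta\cdot M).
\end{align*}
Observe that $E_0=\tr Q'$, $E_3=4\tr Q$ and $G=4Q(n)-Q'(n)$.

Choose $n$ with $Jn=(\det J)n$. Then $J$ acts on $n^\perp$ as a rotation about $n$ by some angle $2\phi$. Let $f_1,f_2$ be an orthonormal basis of $n^\perp$, and obtain $v_1,v_2$ by rotating it through $-\phi$. The pairs $(v_i,Jv_i)$ give
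\[
D_i=2\sin\phi\;n\times f_i,\qquad M_i=\cos\phi\;f_i\qquad(i=1,2).
\]
Taking $v_3=(\det J)n$ gives $(D_3,M_3)=(0,n)$ or $(2n,0)$. With $\theta=-2\sin\phi\cos\phi\;n$, we have for all $u,u'\in\R^3$
\[
\sum_iD_i\times M_i=2\theta,\qquad\sum_i(u\cdot D_i)(u'\cdot M_i)=\theta\cdot(u\times u').
\]
Hence $\sum_iR(D_i,M_i)=w\cdot\theta$. The $Q$ and $Q'$ terms with $i=1,2$ add up to
\[
(E_3-4Q(n))\sin^2\phi+(E_0-Q'(n))\cos^2\phi .
\]
The term with $i=3$ is $Q'(n)$ or $4Q(n)$, and the claim follows.
\end{proof}

\subsection{Estimates}
We assume $p+q>0$ in this subsection, and set
\[
(\pi_1,\pi_2,\pi_3)=\frac{(p,4q,9r)}m,\qquad\omega=\frac{pq}{p+4q},\qquad\kappa=\max\big(\tfrac83q,18\omega\big).
\]
Thus $\pi_1+\pi_2+\pi_3=1$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:omega}
\lambda p+\lambda'q\ge(2\sqrt\lambda+\sqrt{\lambda'})^2\,\omega\qquad(\lambda,\lambda'\ge0).
\end{equation}
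In particular $p\ge4\omega$, $q\ge\omega$ and $p+q\ge9\omega$. Write $\alpha=x+\alpha'$, where $\alpha'\perp x$. By \eqref{eq:T},
\begin{equation}\label{eq:basic}
|Tv|^2\le\tfrac43r|v|^2,\quad|Z(n)|\le\sqrt{yr},\quad|\alpha'|^2\le\tfrac9{16}p^2r,\quad(\alpha'\cdot n)^2\le\tfrac9{16}pyr .
\end{equation}

\begin{lemma}\label{lem:E013}
We have
\[
E_0\ge\tfrac92p+\tfrac{16}3q-\kappa,\qquad E_1\ge\tfrac12p+\tfrac43q+\tfrac{26}3\omega,\qquad E_3\ge12-8\pi_1 .
\]
\end{lemma}
\begin{proof}
The bound for $E_3$ follows from $\frac8m|\alpha'|^2\le\frac12p^2\pi_3$.

Split $\beta$ into its components along $a$ and orthogonal to $a$. By \eqref{eq:T} there are $r_1,r_2\geq0$ with $r_1+r_2\le r$ such that
\[
|\beta|^2\le48qr_1+(3\sqrt{pq}+6\sqrt{qr_2})^2\le\tfrac{16}3q\cdot9r_1+(9\omega+4q)(p+4q+9r_2).
\]
Hence $\frac2m|\beta|^2\le8q+\kappa$. This proves the bound for $E_0$, and it also gives
\[
E_1\ge4+\tfrac92p-\tfrac94y-\kappa-4\sqrt{yr}-\tfrac8m(\alpha\cdot n)^2 .
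\]
Write $m=(p+4q+4r)+5r$. By Cauchy-Schwarz and \eqref{eq:basic},
\[
\frac8m(\alpha\cdot n)^2\le\frac{8(p-y)}{p+4q+4r}+\frac9{10}py\le8(p-y)\frac{p+q}{p+4q}+y .
\]
Using also $4\sqrt{yr}\le y+4r$, we obtain
\[
E_1\ge\tfrac{17}2p+4q-\kappa-\tfrac{17}4y-8(p-y)\frac{p+q}{p+4q}.
\]
The right side is affine in $y\in[0,p]$. Its values at the endpoints give
\[
E_1-\tfrac12p-\tfrac43q\ge\min\big(\tfrac83q+24\omega,\ \tfrac{15}4p+\tfrac83q\big)-\kappa .
\]
If $\kappa=\frac83q$, this is at least $15\omega$. If $\kappa=18\omega$, it is at least $\frac{26}3\omega$, because $q\ge\omega$ and $\frac{15}4p+\frac83q\ge30\omega$ by \eqref{eq:omega}.
\end{proof}

\begin{lemma}\label{lem:E2}
If $\pi_1\le\frac14$, then $E_2\ge5$. If $\pi_1\ge\frac14$, then $E_2\ge\frac{20}3(1-\pi_1)$.
\end{lemma}
\begin{proof}
Since $\beta\cdot n=3a\cdot(x\times n+2Tn)$, we have $(\beta\cdot n)^2\le9q(y+4Z(n)+\frac{16}3r)$. Put $\mu=18q/m$. The bound for $E_3$ yields
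\[
E_2\ge8(1-\pi_1)+4q+(2-\mu)y+4(1-\mu)Z(n)-\tfrac{16}3\mu r .
\]
Use $4|Z(n)|\le2y+2r$ if $\mu\le1$, and $4|Z(n)|\le y+4r$ if $\mu\ge1$. Since $0\le y\le p$, we get $E_2\ge8(1-\pi_1)-\max_j\Lambda_j$, where
\[
\Lambda_1=(2+\tfrac{10}3\mu)r-4q,\quad\Lambda_2=(\tfrac{28}3\mu-4)r-4q,\quad\Lambda_3=\Lambda_2+(2\mu-3)p .
\]
Let $k=4q+9r-3p=m(1-4\pi_1)$ and $F_j=4(4q+9r)(p+q+r)-3m\Lambda_j$. Then
\begin{equation}\label{eq:E2}
E_2\ge\frac{20}3(1-\pi_1)+\frac{\min_jF_j}{3m}=5+\frac{\min_jF_j+5k}{3m}.
\end{equation}
Expanding, we find
\begin{align*}
F_1&=28pq+30pr+64q^2-44qr-18r^2,\\
F_2&=28pq+48pr+64q^2-296qr+144r^2,\\
F_3&=9p^2-44pq+129pr+64q^2-296qr+144r^2 .
\end{align*}
The following four expressions are nonnegative for $p,q,r\ge0$:
\begin{align*}
F_1+5(q+r)k&=13pq+15pr+84q^2+21qr+27r^2,\\
F_2+5(q+r)k&=13pq+33pr+21(4q^2-11qr+9r^2),\\
F_3+(5q+5r-p)k&=\tfrac{21}{16}(8q-3p-11r)^2+\tfrac3{16}p^2+\tfrac{147}8pr+\tfrac{483}{16}r^2,\\
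F_3+14rk&=(8q-\tfrac{11}4p-15r)^2+\tfrac{23}{16}p^2+\tfrac92pr+45r^2 .
\end{align*}
If $k\ge0$, the first three give $F_j+5k\ge0$ for all $j$. If $k\le0$, the first, second and fourth give $F_j\ge0$ for all $j$. Now apply \eqref{eq:E2}.
\end{proof}

\begin{lemma}\label{lem:w}
We have $|w|^2\le0.996\,\min(E_0E_2,E_1E_3)$.
\end{lemma}
\begin{proof}
Let $\beta'=3a\times x$ and $\beta''=6Ta$. Let $a_\parallel$ and $a_\perp$ be the components of $a$ along $x$ and orthogonal to $x$. Since $x\times\beta'=3p\,a_\perp$,
\[
w=(3+p-12\pi_1)a_\perp+(3-2p)a_\parallel-\tfrac4m(\alpha\times\beta''+\alpha'\times\beta').
\]
The vector $\alpha'\times\beta'$ is parallel to $x$, hence orthogonal to $x\times\beta''$. Together with $|\beta'|^2\le9pq$ and $|\beta''|^2\le48qr$, this gives
\begin{align*}
|\alpha\times\beta''+\alpha'\times\beta'|^2&\le p|\beta''|^2+|\alpha'|^2(|\beta'|+|\beta''|)^2\\
&\le pqr\big(48+\tfrac9{16}(3p+\sqrt{48pr})^2\big)\le64pqr .
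\end{align*}
In the last step we used $\sqrt{48pr}\le\frac94p+\frac{16}3r$. Therefore
\begin{equation}\label{eq:w}
|w|\le\max\big(|3+p-12\pi_1|,\,3-2p\big)\sqrt q+\tfrac{32}m\sqrt{pqr}.
\end{equation}

\medskip\noindent\emph{The case $\pi_1\le\frac14$.} The maximum in \eqref{eq:w} is at most $3$, since $p\le9\pi_1$. Also $m^2\ge36(p+4q)r$. So $|w|\le3\sqrt q+\frac{16}3\sqrt\omega$, and for $\lambda,\lambda'>0$,
\[
|w|^2\le\Big(\frac9\lambda+\frac{256}{9\lambda'}\Big)(\lambda q+\lambda'\omega).
\]
If $\kappa=\frac83q$, then $E_0\ge\frac83q+18\omega$. If $\kappa=18\omega$, then $E_0\ge\frac{10}3q+14\omega$, because $\frac92p+2q\ge32\omega$. In both cases $|w|^2\le4.96E_0$, while $E_2\ge5$. Next, $E_1\ge\frac43q+\frac{32}3\omega$ gives $|w|^2\le9.42E_1$, while $E_3\ge10$.

\medskip\noindent\emph{The case $\pi_1\ge\frac14$.} Now $4q+9r\le3p$, so $p\ge\frac47$ and $3-2p\le2\le8\pi_1$. Also $|3+p-12\pi_1|\le8\pi_1$, since $1\le4\pi_1\le3+p$. Thus \eqref{eq:w} gives
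\begin{equation}\label{eq:wtip}
|w|\le\sqrt{p\pi_2}\,\big(4\sqrt{\pi_1}+\tfrac{16}3\sqrt{\pi_3}\big).
\end{equation}
We have $\omega\ge\pi_1q\ge q/4$, so $\kappa=18\omega$. By \eqref{eq:omega}, $p+\frac{16}3q\ge18\omega$, and hence $E_0\ge\frac72p$. Put $\eps=1-\pi_1$. Since $\pi_2\le\eps$ and $\sqrt{\pi_2\pi_3}\le\eps/2$,
\[
|w|^2\le p\eps\big(4\sqrt{\pi_1}+\tfrac83\sqrt\eps\big)^2\le\tfrac{208}9p\eps\le\tfrac{208}{210}E_0E_2 .
\]
For the other product, let $e=12-8\pi_1=4\pi_1+12\pi_2+12\pi_3$, so that $e\le\min(10,E_3)$. Applying Cauchy-Schwarz to \eqref{eq:wtip},
\[
|w|^2\le\tfrac{172}{27}\,p\pi_2(4\pi_1+12\pi_3)\le\tfrac{172}{27}\,p\pi_2(1-\tfrac65\pi_2)\,e .
\]
Since $\omega\geq p\pi_2/4$, we have
\[
E_1\ge\tfrac12p+10\omega\ge p(\tfrac12+\tfrac52\pi_2)\ge\tfrac{32}5\,p\pi_2(1-\tfrac65\pi_2).
\]
The last inequality holds because $7.68z^2-3.9z+0.5$ has negative discriminant. Hence $|w|^2\le\frac{215}{216}E_1E_3$.
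\end{proof}

These estimates give the theorem of this section.

\begin{theorem}\label{thm:sub}
Let $\chi=|x|^2\rho^{-4}+|a|^2\rho^{-6}$. There are absolute constants $c_0,C_0>0$ such that, on $\mathfrak k\setminus\{0\}$,
\[
\cL_J\log\rho\ge c_0\chi,\qquad|\sigma_{v,v'}\log\rho|^2\le C_0\chi\,(|v|^2+|v'|^2)
\]
for all $J$ of norm at most one and all $v,v'\in\R^3$.
\end{theorem}
\begin{proof}
By homogeneity we may assume $\rho=1$, so that $\chi=p+q$. Differentiating \eqref{eq:rho} once gives $2(p+2q+3r)\,\sigma\log\rho=\sigma(p+q+r)$. Every term on the right contains a factor $x$ or $a$, which proves the second inequality.

The operator $\cL_J$ is affine in $J$, and every contraction is a convex combination of orthogonal matrices. So we may assume that $J$ is orthogonal. If $p+q=0$, then $w=0$ and $(E_0,E_1,E_2,E_3)=(0,4,8,12)$, and Lemma \ref{lem:reduce} applies directly. Otherwise Lemmas \ref{lem:reduce} and \ref{lem:w} give
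\[
6\,\cL_J\log\rho\ge(1-\sqrt{0.996})\min_jE_j .
\]
Lemma \ref{lem:E013} gives $E_0\ge\frac52(p+q)$, $E_1\ge\frac12(p+q)$ and $E_3\ge4$. By Lemma \ref{lem:E2}, $E_2>0$ when $p<1$. When $p=1$ we have $E_2=\frac{17}2-6y>0$. By compactness, $E_2$ is bounded below by a positive constant.
\end{proof}

\section{Co-adapted couplings}

\subsection{The Brownian case}
We now prove the main result of the paper.

\begin{theorem}\label{thm:main}
Let $d,N\ge3$ and $g,g'\in\G_N(\R^d)$. Let $W,W'$ be $d$-dimensional Brownian motions with respect to one filtration. Let $u,u'$ be progressively measurable and almost surely locally square integrable. Set
\[
B=W+\int_0^\cdot u_s\,ds,\qquad B'=W'+\int_0^\cdot u'_s\,ds,
\]
and $X=S_N(B)$, $X'=S_N(B')$.
\begin{itemize}
\item[(a)] Almost surely, for every $t\geq0$, the equality $gX_t=g'X'_t$ implies that $g=g'$ and that $B=B'$ on $[0,t]$.
\item[(b)] If $u=u'=0$ and $g\ne g'$, then $\inf_t\dcc(gX_t,g'X'_t)>0$ almost surely. If moreover the first layers $b,b'\in\R^d$ of $g,g'$ differ, then
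\[
\PP\Big(\inf_{t\ge0}\dcc(gX_t,g'X'_t)\le\eps\Big)\le C\Big(\frac\eps{|b-b'|}\Big)^\gamma
\]
for all $\eps>0$, with absolute constants $C,\gamma>0$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\Pi:\R^d\to\R^3$ be linear with $\Pi\Pi^{\mathsf T}=I$. Since $N\ge3$, it extends to a homomorphism $\G_N(\R^d)\to\mathbb K$, which does not increase Carnot-Carath\'eodory distances. Put
\[
\zeta_t=\log\Pi\big((gX_t)^{-1}g'X'_t\big).
\]
By the chain rule, $\zeta$ solves the Stratonovich equation with vector fields $\sigma_1,\dots,\sigma_6$ driven by $(\Pi B,\Pi B')$. Let $J_t$ be the correlation matrix of $\Pi W$ and $\Pi W'$, and let $e_t=|u_t|^2+|u'_t|^2$.

While $\zeta_t\ne0$, It\^o's formula and Theorem \ref{thm:sub} show that $\log\rho(\zeta_t)$ has drift
\[
\cL_{J_t}\log\rho+\sigma_{\Pi u_t,\Pi u'_t}\log\rho\ \ge\ \frac{c_0}2\chi-\frac{C_0}{2c_0}e_t .
\]
Its quadratic variation grows at rate at most $6C_0\chi$. Take $\gamma=c_0/(6C_0)$ and fix $s\ge0$. On the event $\{\zeta_s\ne0\}$, the process
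\[
F_t=\rho(\zeta_t)^{-\gamma}\exp\Big(-\int_s^te_r\,dr\Big)
\]
is then a positive local supermartingale from time $s$ until the first zero of $\zeta$. The maximal inequality gives, for the supremum over this time interval,
\begin{equation}\label{eq:max}
\PP\big(\sup F\ge\lambda\,\big|\,\cF_s\big)\le\rho(\zeta_s)^{-\gamma}/\lambda .
\end{equation}
So $\sup F<\infty$, and $\zeta$ does not vanish after time $s$. If $e=0$, then $\inf_{t\ge s}\rho(\zeta_t)>0$ as well. Almost surely, these conclusions hold simultaneously for all rational $s$ and all projections $\Pi$ onto three coordinates.

Suppose that $B$ and $B'$ do not agree on $[0,t]$. The first layer of $(gX_s)^{-1}g'X'_s$ is $b'-b+B'_s-B_s$, which is then nonzero at some rational $s<t$. So $\zeta_s\ne0$ for some coordinate projection. It follows that $\zeta_t\ne0$, and $gX_t\ne g'X'_t$. If $B=B'$ on $[0,t]$, then $X_t=X'_t$, and $gX_t=g'X'_t$ forces $g=g'$. This proves (a).

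For (b), note that $\rho(\zeta_t)\le C\dcc(gX_t,g'X'_t)$. If $B\not\equiv B'$, the argument above bounds the distance below after some rational time $s$. On $[0,s]$ the distance is continuous and positive by (a). If $B\equiv B'$, then $(gX_t)^{-1}g'X'_t$ is conjugate to $g^{-1}g'$. Conjugation preserves the lowest nonzero layer of the logarithm, so the distance is again bounded below. Finally, choose $\Pi$ with $|\Pi(b'-b)|=|b'-b|$. Then $\rho(\zeta_0)\ge|b'-b|$, and \eqref{eq:max} with $s=0$ gives the estimate.
\end{proof}

\subsection{The classification}
For $H\neq1/2$, co-adapted couplings already fail at the first level. The reason is the classical nonlocality of fractional integration.

\begin{proposition}\label{prop:nonlocal}
Let $H\ne1/2$ and let $B,B'$ be co-adapted. Almost surely, if $B'-B$ is eventually constant, then $B'\equiv B$.
\end{proposition}
\begin{proof}
In the notation of \eqref{eq:NVV}, put $y=Y'-Y$ and $z=M'-M$. Then $z$ is a continuous martingale. Fix an integer $L$, and work on the event that $B'-B$ is constant on $[L,\infty)$. Then so is $y$. For $t>L$, \eqref{eq:NVV} gives
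\begin{align*}
\frac1c\int_0^tz_s\,ds&=y_L\frac{t^{1-\nu}}{1-\nu}+\int_0^L(t-s)^{-\nu}(y_s-y_L)\,ds\\
&=y_L\frac{t^{1-\nu}}{1-\nu}+\sum_{k\ge0}\binom{-\nu}k(-1)^kt^{-\nu-k}\int_0^Ls^k(y_s-y_L)\,ds .
\end{align*}
So $z$ is smooth on $(L,\infty)$. Its quadratic variation there vanishes, and hence $z$ is constant there. The left side is therefore affine in $t>L$. As $\nu$ is not an integer, all coefficients on the right must vanish. Thus $y_L=0$ and all moments of $y$ on $[0,L]$ vanish. This gives $y\equiv0$ and $B'\equiv B$.
\end{proof}

\begin{theorem}
Let $d\ge3$, $H>1/4$ and $g\neq g'$. A successful co-adapted coupling exists if and only if $H=1/2$ and $N\le2$. In all other cases, $\tau=\infty$ almost surely for every co-adapted coupling.
\end{theorem}
\begin{proof}
Kendall \cite{K07} constructs, in every dimension and from any initial values, a co-adapted coupling under which the Brownian motions and all their L\'evy areas agree at a finite stopping time. Continuing synchronously settles the case $H=1/2$, $N\le2$. The case $H=1/2$, $N\ge3$ is Theorem \ref{thm:main}. Let $H\ne1/2$. On $\{\tau<\infty\}$ the path $B'-B$ is eventually constant, so $B'\equiv B$ by Proposition \ref{prop:nonlocal}. Then $X'\equiv X$, which contradicts $g\ne g'$.
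\end{proof}

\section{Coupling by change of measure}

In this section $H\ne1/2$, and $(\cF_t)$ is the filtration of $B$. We first solve a linearized problem approximately, and then iterate the solution on shrinking intervals.

Let $L^{\infty-}=\bigcap_{p<\infty}L^p$, with its Fr\'echet topology. An \emph{elementary control} on $[0,1]$ is a path $h$ with $h_0=0$ whose derivative is a finite sum of terms $\kappa\psi$. In each term, $\psi\in C_c^\infty((s,1);\R^d)$ for some $s\in[0,1)$, and $\kappa\in L^{\infty-}$ is $\cF_s$-measurable.

\begin{lemma}\label{lem:approx}
Let $\mathcal R$ be the closure in $L^{\infty-}$ of the space of random variables $\int_0^1\Ad_{X_t}\dot h_t\,dt$, where $h$ is an elementary control. Then $\mathcal R$ contains every constant $\xi\in\mathfrak g$.
\end{lemma}
\begin{proof}
Let $\mathfrak e$ be the space of those $\xi\in\mathfrak g$ such that $\kappa\Ad_{X_s}\xi\in\mathcal R$ for every $s\in[0,1)$ and every $\cF_s$-measurable $\kappa\in L^{\infty-}$. It suffices to show that $\mathfrak e=\mathfrak g$. Taking $\psi$ concentrated just after $s$ shows that $\R^d\subset\mathfrak e$.

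Let $\xi\in\mathfrak e$, and fix $s$, $\kappa$ and $i\le d$. For large $n$, put $\eps=n^{-2}$ and $s_l=s+l\eps$. The variable
\[
\frac\kappa n\sum_{l=1}^n\eps^{-2H}B^i_{s_{l-1},s_l}\big(\Ad_{X_{s_{l+1}}}\xi-\Ad_{X_{s_l}}\xi\big)
\]
belongs to $\mathcal R$. By scaling, we have in every $L^p$
\[
\Ad_{X_{s_{l+1}}}\xi-\Ad_{X_{s_l}}\xi=\Ad_{X_s}[B_{s_l,s_{l+1}},\xi]+O\big(\eps^H(n\eps)^H\big).
\]
So this variable equals $\kappa\Ad_{X_s}[\Theta_n,\xi]+O(n^{-H})$, where $\Theta_n$ has the law of $\frac1n\sum_{l=1}^nB^i_{l-1,l}B_{l,l+1}$. By the ergodic theorem, $\Theta_n\to(2^{2H-1}-1)e_i$ in $L^{\infty-}$, where $e_i$ is the $i$-th basis vector. This limit is nonzero because $H\neq1/2$. Hence $[e_i,\xi]\in\mathfrak e$, and $\mathfrak e=\mathfrak g$ by induction on the layers.
\end{proof}

\begin{theorem}
Let $H\in(1/4,1)$ with $H\ne1/2$, and let $d,N\ge1$ and $g,g'\in\G_N(\R^d)$. There is an adapted continuous process $h$ of bounded variation such that, almost surely, $\|h\|_{\bH}<\infty$ and
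\[
gS_N(B)_t=g'S_N(B+h)_t\qquad\text{for all large }t .
\]
For $H=1/2$, $d,N\ge3$ and $g\ne g'$, no such process exists.
\end{theorem}
\begin{proof}
The last assertion is Theorem \ref{thm:main}(a) with $W'=W$. We prove the first in three steps.

\medskip\noindent\emph{Step 1: a contraction on the unit interval.} Fix a Euclidean norm and a basis $(\xi_i)$ of $\mathfrak g$. Given elementary controls $h^i$, let $h^\xi=\sum_ic_ih^i$ for $\xi=\sum_ic_i\xi_i$, and put
\[
\Psi(\xi)=\Delta_{2^H}\log\big(X_1^{-1}\,e^\xi\,S_N(B+h^\xi)_1\big).
\]
This is a polynomial in $\xi$ with coefficients in $L^{\infty-}$, and $\Psi(0)=0$. Its derivative at $0$ is
\[
\Psi'(0)\xi=\Delta_{2^H}\Ad_{X_1^{-1}}\Big(\xi+\int_0^1\Ad_{X_t}\dot h^\xi_t\,dt\Big).
\]
This is the variation of constants formula for smooth $B$, and it extends to rough paths by continuity. By Lemma \ref{lem:approx} we can choose the $h^i$ so that $\E\|\Psi'(0)\|\le\frac14$. Hence there are $\eta>0$ and a positive functional $\Lambda$ of $B|_{[0,1]}$ such that
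\[
|\Psi(\xi)|\le\Lambda|\xi|\quad\text{for }|\xi|\le\eta,\qquad\E\Lambda\le\tfrac12 .
\]

\medskip\noindent\emph{Step 2: one attempt.} Suppose that $h$ has been defined up to a deterministic time $t_0$, and let $L>0$. Put $t_j=t_0+L(1-2^{-j})$, $L_j=t_{j+1}-t_j$, and
\[
B^{(j)}_s=L_j^{-H}B_{t_j,t_j+L_js},\qquad s\in[0,1].
\]
Each $B^{(j)}$ is an fBm. The sequence $(B^{(j)})$ is Gaussian and stationary, and its law does not depend on $t_0$ or $L$. Its correlations tend to zero, so it is ergodic. Let $\Psi_j$, $\Lambda_j$ and $h_j^\xi$ be the objects of Step 1 built from $B^{(j)}$. Define
\[
\zeta_j=\Delta_{L_j^{-H}}\log\big((gX_{t_j})^{-1}g'S_N(B+h)_{t_j}\big).
\]
As long as $|\zeta_j|\le\eta$, extend $h$ to $[t_j,t_{j+1}]$ by
\[
h_{t_j+L_js}=h_{t_j}+L_j^H\,h_j^{\zeta_j}(s).
\]
This extension is adapted, and it gives $\zeta_{j+1}=\Psi_j(\zeta_j)$. If some $|\zeta_j|$ exceeds $\eta$, abandon the attempt and keep $h$ constant until $t_0+L$.

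By Jensen's inequality and the ergodic theorem, $\prod_{j<n}\Lambda_j$ tends to zero exponentially fast. So if the attempt is never abandoned, $|\zeta_j|$ decays exponentially. The Cameron-Martin norm of the $j$-th piece of $h$ is at most $C|\zeta_j|\sum_i[h^i_j]$. The factors $\sum_i[h^i_j]$ are identically distributed and integrable, so they grow subexponentially. The norms of the pieces are therefore summable, and likewise their total variations. By continuity, the two signatures then agree at time $t_0+L$.

\medskip\noindent\emph{Step 3: repetition.} The attempt is not abandoned if
\[
|\zeta_0|\,\sup_{n\ge0}\prod_{j<n}\Lambda_j\le\eta .
\]
The supremum is finite and its law does not depend on $L$, whereas $\zeta_0\to0$ as $L\to\infty$. We can therefore make consecutive attempts, on intervals of deterministic lengths, so that the $k$-th is abandoned with probability at most $2^{-k}$. Almost surely one of them succeeds. From then on $\zeta_j=0$, the path $h$ is constant, and the signatures agree. Only finitely many attempts contribute to $h$, so $\|h\|_{\bH}<\infty$.
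\end{proof}

\end{document}
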